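# An asymptotic formula for the toroidal $n$-queens problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T(n)$ count the placements of $n$ non-attacking queens on the $n\times n$ toroidal board. For $n$ coprime to $6$, Bowtell and Keevash matched an upper bound of Luria to show that $T(n)=((1+o(1))n/\mathrm e^3)^n$, which determines $T(n)$ up to a factor $\mathrm e^{o(n)}$. We prove that
$$T(n)=\mathrm e^{-3/2}\left(1+2/n+O(n^{-2})\right)n^3\,n!^3/n^{2n}.$$
More generally, we count the strong complete mappings of every abelian group of odd order to the same precision. The proof combines a local limit theorem, derived from Gaussian isoperimetry and the Gowers $U^3$ norm, with an entropy bound and an extrapolation from partial configurations.

## 1. Introduction

### 1.1. The toroidal $n$-queens problem

On the toroidal board $\mathbb Z_n^2$, a queen at $(x,y)$ attacks every square with the same value of $x$, $y$, $x+y$ or $x-y$. In 1918 Pólya [14] showed that the number $T(n)$ of placements of $n$ non-attacking queens is positive exactly when $n\equiv1,5 \pmod 6$. Rivin, Vardi and Zimmermann [16] conjectured that $\log T(n)=\Theta(n\log n)$ for these $n$. Luria [12] proved that $T(n)\le((1+o(1))n/\mathrm e^3)^n$. Bowtell and Keevash [2] then used a random greedy process and absorption to obtain
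$$T(n)=\left((1+o(1))\,n/\mathrm e^3\right)^n .$$
As far as we know this is the best previous estimate, and it is the one quoted in the recent papers [8, 11]. Lee [11] has refined the count of *partial* configurations, to within a factor $\exp(o(n^{3/4}))$.

Our main result is an asymptotic formula for $T(n)$, together with its first correction term.

**Theorem 1.1.** *For $n\equiv 1,5\pmod 6$,*
$$T(n)=\mathrm e^{-3/2}\left(1+\frac2n+O\!\left(\frac1{n^2}\right)\right)\frac{n^3\,n!^3}{n^{2n}} .$$
*In particular, $T(n)\sim(2\pi/\mathrm e)^{3/2}\,n^{9/2}\,(n/\mathrm e^3)^n$.*

### 1.2. Reformulations of the problem

A *strong complete mapping* of an abelian group $G$ is a bijection $f:G\to G$ such that $x+f(x)$ and $x-f(x)$ are also bijections. Write $T(G)$ for their number, so that $T(n)=T(\mathbb Z_n)$. Equivalently, $T(G)$ counts the perfect matchings of the $4$-partite hypergraph whose parts are four copies of $G$ and whose edge set is
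$$E=\{(x,y,x+y,x-y):x,y\in G\}.$$
By a theorem of Evans [7], an abelian group of odd order has $T(G)>0$ exactly when its Sylow $3$-subgroup is trivial or non-cyclic.

Let $b(G)$ be the number of symmetric bi-additive maps $G\times G\to\mathbb R/\mathbb Z$. If $G=\bigoplus_i\mathbb Z_{n_i}$ then $b(G)=\prod_{i\le j}\gcd(n_i,n_j)$. Put $G[3]=\{x:3x=0\}$. Since $b(\mathbb Z_n)=n$, the following result contains Theorem 1.1.

**Theorem 1.2.** *Let $G$ be an abelian group of odd order $n$ whose Sylow $3$-subgroup is trivial or non-cyclic. Then, with an absolute implied constant,*
$$T(G)=\mathrm e^{-3/2}\left(1+\frac2n+\frac{2|G[3]|}{n^2}+O\!\left(\frac1{n^2}\right)\right)\frac{n^2\,b(G)\,n!^3}{n^{2n}} .$$

### 1.3. Semi-queens

Ignoring one family of diagonals gives the semi-queens problem. Eberhard, Manners and Mrazović [3] solved it by the circle method, obtaining $(\mathrm e^{-1/2}+o(1))n!^2/n^{n-1}$ configurations for odd $n$. They later treated general groups [4] and quasirandom Latin squares [5]. Theorem 1.1 is the corresponding statement for queens.

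The additional difficulty is that the forms $x,y,x+y,x-y$ satisfy a quadratic identity, so they are not controlled by ordinary Fourier analysis. Accordingly, the edge lattice described in [2] involves one quadratic and two linear congruences modulo $n$. These account for the factor $n^3$ in Theorem 1.1.

### 1.4. Strategy overview

Let $r_j$ be the suitably normalised number of matchings with $j$ edges. We recover $r_n$ by polynomial extrapolation, in three steps.

1. *The local limit theorem.* For $m$ a small constant multiple of $n$, we describe the multiset of vertices covered by $m$ independent random edges, with exponentially small error. It follows that $r_n$ is essentially $n^2b(G)$ times the value obtained by extrapolating $r_j$ from $j=n-m$.
2. *The partial matching count.* We show that high-order differences of $r_j$ are very small for $j\le n-m$. The extrapolation can therefore start at $j=0$ instead.
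3. *The main term.* We evaluate the resulting series using cumulants.

Several of the tools are borrowed. The expansion over systems of partitions in step 3 follows [4, 5], and expansions of tensor permanents about the all-ones tensor are familiar from Barvinok's work [1]. Our entropy bound uses the random-order method of Radhakrishnan [15] and Luria [12]; as in [11], we first reveal the covered set. The isoperimetric decomposition in step 1 is modelled on Borell's treatment of Gaussian chaos (see [10]). We do not use the results of [2].

**Organisation.** Section 2 collects notation and quoted results. Section 3 states the three steps precisely and studies the multilinear form associated with $E$. Section 4 proves the local limit theorem, and Section 5 completes steps 1 and 2. Section 6 computes the main term and proves Theorem 1.2.

## 2. Definitions, notation and preliminaries

Throughout, $G$ is as in Theorem 1.2 and $n$ is large. We write $(n)_k=n(n-1)\cdots(n-k+1)$ and note that $n^k/(n)_k\le \mathrm e^k$ for $k\le n$. The letter $C$ denotes an absolute constant, which may change between occurrences. Averages, inner products and $L^q$ norms on a finite set refer to the uniform probability measure.

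Let $V=V_1\sqcup\dots\sqcup V_4$, where each $V_l$ is a copy of $G$. The elements of $\Omega=G^4$ are *quadruples*, which we also view as subsets of $V$. Since $n$ is odd, **any two vertices in different parts lie in exactly one edge of $E$**. Define functions on $\Omega$ by
$$\lambda=n^2 1_E,\qquad w=\lambda-1 .$$

A *weighting* is a function $a:V\to\mathbb C$. We write $a_l$ for its restriction to $V_l$ and put $a^e=\prod_{v\in e}a(v)$. It is a *unit* weighting if $\|a_l\|_2=1$ for all $l$. For $P:\Omega^m\to\mathbb C$, put
$$P[a]=\mathbb E_{e_1,\dots,e_m\in\Omega}\,P(e_1,\dots,e_m)\,a^{e_1}\cdots a^{e_m}.$$
For example, $\lambda[a]=\mathbb E_{x,y}\,a_1(x)a_2(y)a_3(x+y)a_4(x-y)$.

### 2.1. The Gowers norm

For $f:G\to\mathbb C$, let
$$D_f(h,k)=\mathbb E_x f(x)\overline{f(x+h)}\,\overline{f(x+k)}f(x+h+k),\qquad \|f\|_{U^3}^8=\mathbb E_{h,k}|D_f(h,k)|^2 .$$
A function $Q$ from an abelian group $H$ to $\mathbb R/\mathbb Z$ is *quadratic* if its third differences vanish. When $|H|$ is odd, it can be written uniquely as
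$$Q(x)=Q(0)+\alpha(x)+B(x,x),$$
with $\alpha$ additive and $B$ symmetric and bi-additive. Indeed, one takes $2B(x,y)=Q(x+y)-Q(x)-Q(y)+Q(0)$.

A *quadratic state* is a function on $G$ of the form
$$x\mapsto (n/|A|)^{1/2}\,1_A(x)\exp(2\pi \mathrm i\,Q(x-x_0)),$$
where $A=x_0+H$ is a coset and $Q$ is quadratic on $H$.

**Theorem 2.1** (Eisner and Tao [6, Section 1 and Theorem 1.4]). *Suppose that $\|f\|_2=1$. Then $\|f\|_{U^3}\le1$, with equality only for quadratic states. For each $\varepsilon>0$ there is $\nu>0$, independent of $G$, such that if $\|f\|_{U^3}\ge1-\nu$ then $\|f-s\|_2\le\varepsilon$ for some quadratic state $s$.*

### 2.2. Probabilistic bounds

**Theorem 2.2** (Gaussian isoperimetry, see [10]). *Let $g$ have density proportional to $\exp(-\|g\|^2)$ on a finite-dimensional Hilbert space. If $\mathcal A$ is closed and $\mathbb P(g\in\mathcal A)\ge1/2$, then $\mathbb P(\operatorname{dist}(g,\mathcal A)>t)\le\exp(-t^2)$ for all $t\ge0$.*

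Let $A=(A_{x_1\dots x_d})$ be a real array and let $\mathcal P$ be a partition of $[d]$. Grouping the indices by the blocks of $\mathcal P$ turns $A$ into a $|\mathcal P|$-linear form. Let $\|A\|_{\mathcal P}$ be the supremum of this form over vectors whose squared entries sum to $1$. Refining $\mathcal P$ cannot increase this norm.

**Theorem 2.3** (Latała [9, Theorem 1]). *If the $g^{(l)}_x$ are independent standard real Gaussians and $q\ge2$, then*
$$\Big\|\sum A_{x_1\dots x_d}\,g^{(1)}_{x_1}\cdots g^{(d)}_{x_d}\Big\|_q\le C_d\sum_{\mathcal P}q^{|\mathcal P|/2}\|A\|_{\mathcal P}.$$

The same bound holds, with an extra factor $(CM)^d$, for independent centred complex variables of modulus at most $M$. To see this, split into real and imaginary parts and replace the variables one at a time. A centred real variable $\alpha$ with $|\alpha|\le M$ satisfies
$$\mathbb E f(\alpha)\le\tfrac12(f(M)+f(-M))\le\mathbb E f(M\sqrt{\pi/2}\,g)$$
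for every convex $f$.

## 3. Key structural properties of the queens hypergraph

### 3.1. Proof overview

Let $\pi_1,\dots,\pi_4:[n]\to G$ be independent uniformly random bijections, and put $\mathbf e_i=(\pi_1(i),\dots,\pi_4(i))$. Define
$$r_j=\mathbb E\prod_{i\le j}\lambda(\mathbf e_i),\qquad\text{so that}\qquad T(G)=r_n\,\frac{n!^3}{n^{2n}}. \tag{1}$$
Let $\Delta r_j=r_{j+1}-r_j$. The $\mathbf e_i$ are exchangeable, so for disjoint $I,J\subseteq[n]$ of sizes $k$ and $j$,
$$\Delta^kr_j=\mathbb E\prod_{i\in I}w(\mathbf e_i)\prod_{i\in J}\lambda(\mathbf e_i). \tag{2}$$
The Newton extrapolation from $j$ to $n$ with $k$ terms is
$$N_k(j)=\sum_{0\le i<k}\binom{n-j}{i}\Delta^ir_j .$$

**Key constants and parameters.** We choose a sufficiently small constant $\delta>0$, then a constant $\gamma>0$ sufficiently small in terms of $\delta$, and then take $n$ large. Set
$$m=\lfloor\gamma n\rfloor,\qquad p=m/n,\qquad k_0=\lceil n^{9/10}\rceil,\qquad k_1=\lceil\delta m\rceil .$$
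Constants implied by $O(\cdot)$ may depend on $\delta$ and $\gamma$, but constants called $C$ may not.

The three steps of the proof are as follows.

**Theorem 3.1.** *We have $r_n=n^2b(G)\,N_{k_1}(n-m)+O(\mathrm e^{-cm})$ for a constant $c>0$.*

**Theorem 3.2.** *If $k_0\le k\le m$ and $0\le j\le n-m$, then $|\Delta^kr_j|\le(Ck/m)^{3k/2}$.*

**Theorem 3.3.** *We have $N_{k_0}(0)=\mathrm e^{-3/2}\left(1+2/n+2|G[3]|/n^2+O(n^{-2})\right)$.*

### 3.2. Extremal weightings

**Lemma 3.4.** *For every weighting $a$ and every $l$,*
$$|\lambda[a]|\le\|a_l\|_{U^3}\prod_{l'\ne l}\|a_{l'}\|_2\le\prod_{l'}\|a_{l'}\|_2 .$$

*Proof.* For uniform $x,y$, the elements $x+y$ and $x-y$ are independent. So two applications of Cauchy–Schwarz give
$$|\lambda[a]|^4\le\|a_1\|_2^4\|a_2\|_2^4\;\mathbb E_{h,k}D_{a_3}(h,k)D_{a_4}(h,-k).$$
A third application bounds the last average by $\|a_3\|_{U^3}^4\|a_4\|_{U^3}^4$. Together with Theorem 2.1, this covers $l=3,4$. For $l=1,2$, parametrise $E$ as $(x+y,x-y,2x,2y)$. ∎

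Call a unit weighting $s$ *extremal* if $\lambda[s]=1$. It determines a function $\mu(e)=\overline{s^e}$ on $\Omega$, which satisfies $\mu[a]=\prod_l\langle a_l,s_l\rangle$. Let $\mathcal X$ be the set of these functions $\mu$.

By Lemma 3.4 and Theorem 2.1, each $s_l$ is a quadratic state. Every subgroup of $G$ is generated by at most $\log_2n$ elements, so there are $\exp(O(\log^3n))$ quadratic states up to scalars. The condition $\lambda[s]=1$ fixes the scalar in $\mu$. Hence
$$|\mathcal X|\le\exp(O(\log^3n)). \tag{3}$$

**Lemma 3.5.** *Let $u$ be a unit weighting, and put $\tau_0=10^{-4}$.*

1. *Lemma 3.4 holds with any $\mu\in\mathcal X$ in place of $\lambda$.*
2. *Every $\mu\in\mathcal X$ satisfies $|\lambda[u]-\mu[u]|\le15(1-|\mu[u]|)^{3/2}$.*
3. *At most one $\mu\in\mathcal X$ has $|\mu[u]|\ge1-\tau_0$.*
4. *For each $\tau>0$ there is $\nu=\nu(\tau)>0$ such that if $|\lambda[u]|\ge1-\nu$ then some $\mu\in\mathcal X$ has $|\mu[u]|\ge1-\tau$.*

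*Proof.* Let $\mu$ come from $s$. As functions on $E$, the products $s_1s_2$ and $s_3s_4$ have norm $1$, and their product has mean $1$. Thus $s_1s_2=\overline{s_3s_4}$ on $E$, and the same holds for the other two pairings. It follows that
$$\lambda[a]=\mu[a]\quad\text{whenever $a_l=s_l$ for at least two values of $l$.} \tag{4}$$
In particular $|\langle f,s_l\rangle|\le\|f\|_{U^3}$ by Lemma 3.4, which proves part 1.

For part 2, write $u_l=t_ls_l+h_l$ with $h_l\perp s_l$. Then $\mu[u]=\prod_l t_l$ and
$$\|h_l\|_2^2=1-|t_l|^2\le2(1-|\mu[u]|).$$
Expand $\lambda[u]$ multilinearly. The term with no $h_l$ is $\mu[u]$, and the terms with one or two vanish by (4). Each of the other five has modulus at most $\max_l\|h_l\|_2^3$.

For part 3, suppose that $\mu$ and $\mu'$ both qualify, where $\mu'$ comes from $s'$. Up to phases, both $s_l$ and $s_l'$ lie within $\sqrt{2\tau_0}$ of $u_l$. So $|\langle s_l',s_l\rangle|\ge1-4\tau_0$, and $\theta=1-|\mu[s']|$ is at most $16\tau_0$. Part 2 applied to $s'$ gives $\theta\le15\theta^{3/2}$, which forces $\theta=0$. Thus each $s_l'$ is a scalar multiple of $s_l$. The scalars multiply to $1$, so $\mu'=\mu$.

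For part 4, take $\varepsilon$ small in terms of $\tau$, and $\nu$ small in terms of $\varepsilon$. By Lemma 3.4 and Theorem 2.1, each $u_l$ is within $\varepsilon$ of a quadratic state $s_l$, supported on a coset $A_l$. Then $|\lambda[s]|^2\ge(1-\nu-4\varepsilon)^2>1/2$.

Let $\Gamma_{12}$ be the set of edges meeting both $A_1$ and $A_2$, and define $\Gamma_{34}$ similarly. These are cosets in the group $E$, of sizes $|A_1||A_2|$ and $|A_3||A_4|$. Their intersection $\Gamma$ is a non-empty coset, and
$$\lambda[s]=\frac{|\Gamma|}{\sqrt{|\Gamma_{12}||\Gamma_{34}|}}\;\mathbb E_{e\in\Gamma}\exp(2\pi\mathrm i\,Q(e))$$
for a quadratic $Q$. The square of the first factor is the reciprocal of an integer. The second factor is a normalised Gauss sum, so its squared modulus is either zero or the reciprocal of the index of the radical of its bilinear form.

As $|\lambda[s]|^2>1/2$, we must have $|\lambda[s]|=1$. After multiplying $s_1$ by a phase, $s$ is extremal, and $|\mu[u]|\ge(1-\varepsilon)^4\ge1-\tau$. ∎

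Let $\mathcal X_0$ consist of the $\mu\in\mathcal X$ for which all four cosets equal $G$.

**Lemma 3.6.** *We have $|\mathcal X_0|=n^2b(G)$. Each $\mu\in\mathcal X_0$ satisfies $\mu\lambda=\lambda$ and $\prod_{i\le n}\mu(\mathbf e_i)=1$. Each $\mu\in\mathcal X\setminus\mathcal X_0$ satisfies $\|\mu\|_1\le3^{-1/2}$.*

*Proof.* The last claim holds because $\|\mu\|_1=\prod_l(|A_l|/n)^{1/2}$.

A member of $\mathcal X_0$ has modulus $1$ and has mean $1$ on $E$, so it equals $1$ on $E$. Thus $\mathcal X_0$ consists of the functions
$$\exp\Big(2\pi\mathrm i\sum_l\big(\alpha_l(x_l)+B_l(x_l,x_l)\big)\Big)$$
for which the sum vanishes on $E$. Since $n$ is odd, we may separate the odd and even parts of this condition and compare terms. It becomes
$$\alpha_1=-\alpha_3-\alpha_4,\qquad\alpha_2=\alpha_4-\alpha_3,\qquad B_4=B_3,\qquad B_1=B_2=-2B_3 .$$
There are $n^2b(G)$ solutions.

It remains to show that $\sum_x\alpha(x)=\sum_xB(x,x)=0$ for all $\alpha$ and $B$. For the first sum, pair $x$ with $-x$. For the second, write $G=\bigoplus_i\mathbb Z_{n_i}g_i$. The cross terms cancel in the same way, leaving
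$$\sum_xB(x,x)=\sum_i\frac{(n/n_i)(n_i-1)(2n_i-1)}{6}\;n_iB(g_i,g_i).$$
Each fraction is an integer, because $3\mid n_i$ implies $3\mid n/n_i$ by the hypothesis on $G$. Since $n_iB(g_i,g_i)=0$, the sum vanishes. ∎

### 3.3. Random weightings

Write $a=1+\alpha$. Any two coordinates of a random edge are independent and uniform, so
$$w[a]=\sum_{S\subseteq[4],\ |S|\ge3}\Big(n^{-2}\sum_{(x_1,\dots,x_4)\in E}\ \prod_{l\in S}\alpha_l(x_l)-\prod_{l\in S}\mathbb E_x\alpha_l(x)\Big). \tag{5}$$

**Lemma 3.7.** *Suppose that the values $a(v)$ are independent, with $\mathbb Ea(v)=1$ and $|a(v)-1|\le M$, where $M\ge1$. Then for $q\ge1$,*
$$\big(\mathbb E|w[a]|^q\big)^{1/q}\le C\left(\frac{M^4\sqrt q}{n}+\Big(\frac{M^2q}{n}\Big)^{3/2}+\Big(\frac{M^2q}{n}\Big)^2\right).$$

*Proof.* We may assume $q\ge2$. We apply Theorem 2.3 to each term of (5). The product of averages has $L^q$ norm at most $(CM\sqrt{q/n})^{|S|}$.

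For the sum over $E$, let $A$ be the indicator array of the projection of $E$ onto the coordinates in $S$. The partition with one block gives $\|A\|_{\mathcal P}=n$. Separating one coordinate from the rest gives a matrix whose rows have disjoint supports of size $n$, so its norm is $\sqrt n$. When $|S|=4$, splitting into two pairs gives a permutation matrix, and every partition with at least three blocks refines such a splitting.

The resulting bounds are
$$CM^3n^{-2}\big(\sqrt q\,n+q^{3/2}\sqrt n\big)\quad\text{and}\quad CM^4n^{-2}\big(\sqrt q\,n+q\sqrt n+q^2\big)$$
for $|S|=3$ and $|S|=4$ respectively. Finally, $q\sqrt n\le\sqrt q\,n+q^2$. ∎

One particular random weighting lets us impose disjointness. Let the values $\zeta(v)$ be independent copies of $2\exp(\mathrm i\theta)$, where $\theta$ has density $(1+\cos\theta)/2\pi$ on $[0,2\pi]$. Then $\mathbb E\zeta(v)=1$, while $\mathbb E\zeta(v)^t=0$ for all integers $t\ge2$. Hence, for any weighting $\xi$,
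$$\Phi_k(\xi):=\mathbb E_\zeta\, w[\zeta\xi]^k=n^{-4k}\sum_{\substack{e_1,\dots,e_k\in\Omega\\ \text{pairwise disjoint}}}\ \prod_{i\le k}w(e_i)\,\xi^{e_i}. \tag{6}$$

## 4. The local limit theorem

The group $S_m^4$ acts on $\Omega^m$ by permuting the $m$ entries in each part separately. Let $\operatorname{Sym}$ denote averaging over this action. For $\mu\in\mathcal X$, define the truncated expansion of $\lambda^{\otimes m}$ about $\mu$ by
$$P_\mu(e_1,\dots,e_m)=\sum_{I\subseteq[m],\ |I|<k_1}\ \prod_{i\in I}(\lambda-\mu)(e_i)\prod_{i\notin I}\mu(e_i).$$

**Theorem 4.1.** *There is $c>0$, depending on $\delta$ but not on $\gamma$, such that for large $n$,*
$$\Big\|\operatorname{Sym}\Big(\lambda^{\otimes m}-\sum_{\mu\in\mathcal X_0}P_\mu\Big)\Big\|_1\le\mathrm e^{-cm}.$$

Observe that $P_\mu[a]=\psi(\lambda[a],\mu[a])$, where
$$\psi(x,y)=\sum_{i<k_1}\binom mi(x-y)^iy^{m-i}.$$
We first prove a pointwise estimate.

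**Lemma 4.2.** *There are $\eta,c_0\in(0,1)$, depending only on $\delta$, with the following property. Let $u$ be a unit weighting. Suppose that $|x-\lambda[u]|\le\eta$, and that $|y_\mu-\mu[u]|\le\eta$ for all $\mu\in\mathcal X$. Then*
$$\Big|x^m-\sum_{\mu\in\mathcal X}\psi(x,y_\mu)\Big|\le(|\mathcal X|+2)\,\mathrm e^{-c_0m}.$$

*Proof.* Choose $\tau_1\in(0,\tau_0]$ with $15\tau_1^{3/2}\le\delta/20$. Let $\nu=\nu(\tau_1)$ be given by Lemma 3.5(4), and take $\eta$ small in terms of $\delta,\tau_1,\nu$. Put $\tau_\mu=1-|\mu[u]|$. There are three cases.

* If $\tau_\mu>\tau_0$, then $|y_\mu|\le1-\tau_0/2$ and $|x-y_\mu|\le3$. Since $\sum_{i<k_1}\binom mi\le(\mathrm e/\delta)^{\delta m}$,
$$|\psi(x,y_\mu)|\le(3\mathrm e/\delta)^{\delta m}(1-\tau_0/2)^{m/2}.$$
This is exponentially small because $\delta$ is small.
* If $\tau_1<\tau_\mu\le\tau_0$, then Lemma 3.5(2) gives
$$|\psi(x,y_\mu)|\le(|y_\mu|+|x-y_\mu|)^m\le(1-\tau_\mu+15\tau_\mu^{3/2}+3\eta)^m\le(1-\tau_1/2)^m .$$
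* If $\tau_\mu\le\tau_1$, then $|x-y_\mu|\le\delta/10$, so
$$|x^m-\psi(x,y_\mu)|\le(1+\eta)^m\sum_{i\ge k_1}\Big(\frac{\mathrm em}{i}\cdot\frac{\delta}{10}\Big)^i\le2(1+\eta)^m2^{-\delta m}.$$

By Lemma 3.5(3), at most one $\mu$ is in the last case. If none is, then $|x|\le1-\nu/2$ by Lemma 3.5(4). In either event, adding the estimates proves the lemma. ∎

*Proof of Theorem 4.1.* Put $P=\lambda^{\otimes m}-\sum_{\mu\in\mathcal X}P_\mu$. Let $g$ be a weighting whose values are independent circularly symmetric complex Gaussians with $\mathbb E|g(v)|^2=n$. Then $g_l$ has density proportional to $\exp(-\|g_l\|_2^2)$. Wick's formula states that
$$\mathbb E\prod_{i\le m}g_l(x_i)\overline{g_l(x_i')}=n^m\,\big|\{\sigma\in S_m:x'_i=x_{\sigma(i)}\text{ for all }i\}\big|.$$
Applying it in each part gives
$$\mathbb E|P[g]|^2=m!^4\,\|\operatorname{Sym}P\|_2^2 . \tag{7}$$

We have $\mathbb E\|g_l\|_2^2=n$. Also $\mathbb E\|g_l\|_{U^3}^8\le Cn^3$. Indeed, a term in the expanded norm has zero expectation if its eight points are distinct. The other terms form a proportion at most $28/n$, and each has expectation at most $24n^4$ in modulus. So, for a suitable $C$, Markov's inequality shows that $g_l$ lies with probability at least $1/2$ in
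$$\mathcal A=\{z:\ \|z\|_2\le2\sqrt n,\ \|z\|_{U^3}\le Cn^{3/8}\}.$$
Write $g_l=z_l+R_lu_l$, where $z_l\in\mathcal A$, $\|u_l\|_2=1$ and $R_l=\operatorname{dist}(g_l,\mathcal A)$. The $R_l$ are independent, and Theorem 2.2 gives $\mathbb ER_l^{2m}\le m!$.

Put $R=\prod_lR_l$ and $R_+=\prod_l(R_l+2\sqrt n)$. Using Minkowski's inequality and $m!^{1/(2m)}\ge\sqrt{m/\mathrm e}$, we obtain
$$\mathbb ER^{2m}\le m!^4,\qquad\mathbb ER_+^{2m}\le O(1)^m\,m!^4 . \tag{8}$$

Now replace $g_l$ by $R_lu_l$ one part at a time. Lemmas 3.4 and 3.5(1) show that, for all $\mu\in\mathcal X$,
$$|\lambda[g]-R\lambda[u]|\le\varepsilon\quad\text{and}\quad|\mu[g]-R\mu[u]|\le\varepsilon,\qquad\text{where }\varepsilon=Cn^{-1/8}R_+ .$$
If $R\ge\varepsilon/\eta$, we apply Lemma 4.2 to $x=\lambda[g]/R$ and $y_\mu=\mu[g]/R$, using that $\psi$ is homogeneous of degree $m$. Otherwise $|\lambda[g]|$ and all the $|\mu[g]|$ are at most $2\varepsilon/\eta$, and we use $|\psi(x,y)|\le(|x|+2|y|)^m$. In both cases,
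$$|P[g]|\le(|\mathcal X|+2)\Big(\mathrm e^{-c_0m}R^m+\big(C\eta^{-1}n^{-1/8}R_+\big)^m\Big).$$
By (7) and (8), it follows that for large $n$,
$$\|\operatorname{Sym}P\|_1\le\|\operatorname{Sym}P\|_2\le2(|\mathcal X|+2)\,\mathrm e^{-c_0m}.$$

Finally, if $\mu\in\mathcal X\setminus\mathcal X_0$, then Lemma 3.6 gives
$$\|\operatorname{Sym}P_\mu\|_1\le\|P_\mu\|_1\le(2\mathrm e/\delta)^{\delta m}3^{-m/4}\le\mathrm e^{-m/5}.$$
By (3), the theorem holds with $c=\min(c_0/2,1/10)$. ∎

## 5. The partial matching count

### 5.1. An entropy bound

Let $W\subseteq V$ have $n'$ vertices in each part, and let $E(W)$ be the set of edges inside $W$. For $j\le n'$, let $M_j$ count the sequences of $j$ disjoint edges in $W$. Put
$$F_j(W)=n^{2j}M_j/(n')_j^4 .$$
This is the mean of $\prod_{i\le j}\lambda(e_i)$ over sequences of $j$ disjoint quadruples in $W$.

**Lemma 5.1.** *If $|E(W)|\ge n^2/2$, then $F_j(W)\le F_1(W)^j\exp(n^{9/10})$ for all $0\le j\le n'$.*

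*Proof.* We may assume that $j\ge1$ and $M_j>0$. Choose one of the $M_j$ sequences $(f_1,\dots,f_j)$ uniformly at random. Let $S$ be the set it covers, and put $S_l=S\cap V_l$. Set $\theta=n^{-1/8}$, and for $v\in W\cap V_l$ define
$$q_v=\mathbb P(v\in S\mid S_1,\dots,S_{l-1}),\qquad z(v)=1/\max(q_v,\theta).$$
These are functions of $S$, and the $q_v$ sum to $j$ in each part. Averaging out $S_4,S_3,S_2,S_1$ in turn shows that
$$\mathbb E\big[z^e1_{e\subseteq S}\big]\le1\qquad\text{for every }e\in E(W). \tag{9}$$

For $0\le i<j$, let $Z_i$ be the sum of $z^e$ over the edges $e\subseteq f_{i+1}\cup\dots\cup f_j$. The matching edges contribute at most $n\theta^{-4}=n^2\theta^4$. Any other edge inside $S$ meets four different matching edges. Given the unordered matching, it is therefore counted in $Z_i$ with probability at most $(1-i/j)^4$. By (9),
$$\mathbb EZ_i\le|E(W)|(1-i/j)^4+n^2\theta^4\le|E(W)|\,(1-i/j+2\theta)^4 .$$

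Write $\mathsf H$ for entropy. Gibbs' inequality and Jensen's inequality give
$$\mathsf H(f_{i+1}\mid S,f_1,\dots,f_i)\le\log\mathbb EZ_i-\mathbb E\log z^{f_{i+1}}.$$
We sum over $i$, using
$$\sum_{t=1}^j\log(t/j+2\theta)\le\log(j!/j^j)+\sum_{t=1}^j2\theta j/t\le-j+O(n^{7/8}\log n).$$
This yields
$$\mathsf H(f_1,\dots,f_j\mid S)\le j\log|E(W)|-4j-\sum_{v\in W}\mathbb E[q_v\log z(v)]+O(n^{7/8}\log n).$$

By the chain rule and subadditivity,
$$\mathsf H(S)\le\sum_{v\in W}\mathbb E\big[-q_v\log q_v-(1-q_v)\log(1-q_v)\big].$$
Now $-q_v\log q_v-q_v\log z(v)\le\theta$, and $-(1-q)\log(1-q)$ is concave. Adding the two entropy bounds therefore gives
$$\log M_j\le j\log|E(W)|-4j-4(n'-j)\log(1-j/n')+O(n^{7/8}\log n).$$
The lemma follows, since
$$\log\frac{(n')_j}{n'^{\,j}}\ge\int_0^j\log(1-t/n')\,dt=-j-(n'-j)\log(1-j/n').\qquad∎$$

From now on let $U=\mathbf e_1\cup\dots\cup\mathbf e_m$, a uniformly random set with $m$ vertices in each part. Let $U'$ contain each vertex independently with probability $p$. Since $m$ is the mode of $\operatorname{Bin}(n,p)$, every non-negative function $f$ satisfies
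$$\mathbb Ef(U)\le(n+1)^4\,\mathbb Ef(U'). \tag{10}$$

**Corollary 5.2.** *For $0\le j\le n-m$ we have*
$$F_j(V\setminus U)\le\exp(15\sqrt p\,m+n^{9/10})\qquad\text{and}\qquad\mathbb E\,F_j(V\setminus U)^2\le\exp(4n^{9/10}).$$

*Proof.* Let $a=1_{V\setminus U}/(1-p)$. Each $a_l$ has mean $1$, and $\|a_l-1\|_2^2\le2p$. Thus $F_1(V\setminus U)=1+w[a]$, and (5) and Lemma 3.4 give $|w[a]|\le15p^{3/2}$. In particular Lemma 5.1 applies, and the first claim follows.

For the second claim, it suffices to show that $\mathbb E\exp(2n|w[a]|)=O(n^4)$. For $q\ge1$, the $q$th term of the exponential series is at most $(2\mathrm en/q)^q\,\mathbb E|w[a]|^q$. If $q\le n$, then (10) and Lemma 3.7 bound this by
$$(n+1)^4\big(Cq^{-1/2}+C\sqrt{q/n}\big)^q .$$
So the terms with $q\le\beta n$ sum to $O(n^4)$, for a small absolute constant $\beta>0$. For $q>\beta n$, the $q$th term is at most $(30\mathrm e\,p^{3/2}/\beta)^q\le2^{-q}$, because $\gamma$ is small. ∎

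### 5.2. Reaching a perfect matching

*Proof of Theorem 3.1.* For $P:\Omega^m\to\mathbb C$, put
$$L(P)=\mathbb E\Big[P(\mathbf e_1,\dots,\mathbf e_m)\prod_{i>m}\lambda(\mathbf e_i)\Big]=\mathbb E\big[P(\mathbf e_1,\dots,\mathbf e_m)\,F_{n-m}(V\setminus U)\big].$$
The second expression shows that $L(P)=L(\operatorname{Sym}P)$. The density of $(\mathbf e_1,\dots,\mathbf e_m)$ with respect to the uniform measure on $\Omega^m$ is at most $(1-p)^{-4m}\le\mathrm e^{8pm}$. By Corollary 5.2,
$$|L(P)|\le\exp\big((8p+15\sqrt p)m+n^{9/10}\big)\,\|\operatorname{Sym}P\|_1 . \tag{11}$$

Clearly $L(\lambda^{\otimes m})=r_n$. For $\mu\in\mathcal X_0$, Lemma 3.6 gives $\lambda=\mu\lambda$ and $\lambda-\mu=\mu w$. So the integrand of $L(P_\mu)$ is the integrand of $L(P_1)$ multiplied by $\prod_{i\le n}\mu(\mathbf e_i)=1$. By (2),
$$L(P_\mu)=L(P_1)=\sum_{i<k_1}\binom mi\Delta^ir_{n-m}=N_{k_1}(n-m).$$

Now apply (11) to $\lambda^{\otimes m}-\sum_{\mu\in\mathcal X_0}P_\mu$. The constant $c$ in Theorem 4.1 does not depend on $\gamma$, so we may assume $8p+15\sqrt p\le c/3$. Since $|\mathcal X_0|=n^2b(G)$, we obtain
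$$|r_n-n^2b(G)N_{k_1}(n-m)|\le\mathrm e^{-cm/2}.\qquad∎$$

### 5.3. High-order differences

*Proof of Theorem 3.2.* Use (2) with $I=[k]$ and $J=\{m+1,\dots,m+j\}$. Given $U$, the two products are independent. By (6),
$$\Delta^kr_j=\Big(\frac{m^k}{(m)_k}\Big)^4\,\mathbb E\big[\Phi_k(1_U/p)\,F_j(V\setminus U)\big].$$
Cauchy–Schwarz, Corollary 5.2 and (10) now give
$$|\Delta^kr_j|\le\mathrm e^{4k}\exp(2n^{9/10})(n+1)^2\,\big(\mathbb E\,\Phi_k(1_{U'}/p)^2\big)^{1/2}.$$
Since $k\ge n^{9/10}$, the factor before the square root is at most $C^k$.

The real polynomial $\Phi_k$ has degree at most one in each variable. For independent real inputs, its second moment therefore depends only on their means and variances. So we may replace $1_{U'}/p$ by the weighting $\xi$ with values $1\pm\sqrt{(1-p)/p}$, the signs being independent and uniform. By (6) and Jensen's inequality,
$$\mathbb E\,\Phi_k(\xi)^2\le\mathbb E|w[\zeta\xi]|^{2k}.$$

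Apply Lemma 3.7 to $\zeta\xi$, with $q=2k$ and $M=5/\sqrt p$. Here $M^2q/n=50k/m$ and $k/m\le1$. Also $M^4\sqrt q/n=O(n^{-1/2})$, which is at most $n^{-3/20}\le(k/m)^{3/2}$ for large $n$. Hence
$$\mathbb E|w[\zeta\xi]|^{2k}\le(Ck/m)^{3k},$$
with $C$ independent of $\gamma$, as required. ∎

## 6. The main term

Put $X=n\,w[\zeta]$. By (2) and (6),
$$\binom ni\Delta^ir_0=\Big(\frac{n^i}{(n)_i}\Big)^3\,\frac{\mathbb EX^i}{i!}. \tag{12}$$
Define the cumulants $\kappa_i$ by the formal identity $\mathbb E\exp(tX)=\exp\big(\sum_{i\ge1}\kappa_it^i/i!\big)$.

### 6.1. Cumulants

A *pattern* on $[i]$ is a tuple $\sigma=(\sigma_1,\dots,\sigma_4)$ of partitions of $[i]$. Its *cells* are the blocks of size at least two, where blocks from different partitions count as different cells. Put
$$\omega(\sigma)=\prod_{\text{cells }K}(-1)^{|K|-1}(|K|-1)!,\qquad\text{so that}\qquad\sum_\sigma|\omega(\sigma)|=i!^4 .$$
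Let $J_\sigma$ be the graph on $[i]$ in which two indices are adjacent if they share a cell. Let $\mathcal E_\sigma$ be the set of $(e_1,\dots,e_i)\in\Omega^i$ such that, for each $l$, the $l$th coordinate is constant on every block of $\sigma_l$.

We apply Möbius inversion on the partition lattice to the disjointness condition in (6). This gives
$$\mathbb EX^i=\sum_\sigma\omega(\sigma)\,n^i\;\mathbb E_{e_1,\dots,e_i\in\Omega}\Big[1_{\mathcal E_\sigma}\prod_tw(e_t)\Big].$$
Each summand factorises over the components of $J_\sigma$. By the exponential formula, $\kappa_i$ is the same sum restricted to connected $J_\sigma$.

The function $w$ has mean zero given any two coordinates. So a summand vanishes unless every index lies in at least three cells. Call $\sigma$ *relevant* if this holds and $J_\sigma$ is connected. Expanding $w=\lambda-1$, we obtain
$$\kappa_i=n^i\sum_{\sigma\text{ relevant}}\omega(\sigma)\sum_{I\subseteq[i]}(-1)^{|I|}\,\mathbb P_I(\mathcal E_\sigma). \tag{13}$$
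Under $\mathbb P_I$ the $e_t$ are independent, uniform on $\Omega$ for $t\in I$ and uniform on $E$ otherwise.

**Lemma 6.1.** *We have $\kappa_1=0$, $\kappa_2=-3+4/n-1/n^2$ and $\sum_{5\le i\le\log^2n}2^i|\kappa_i|=O(n^{-2})$.*

*Proof.* There is no relevant pattern on one index. A relevant pattern on two indices has $d\in\{3,4\}$ cells and contributes $(-1)^d(1-n^{2-d})$. There are four patterns with $d=3$ and one with $d=4$, which gives $\kappa_2$.

Now let $\sigma$ be relevant with $i\ge5$, and fix an ordering of $[i]$. Let $d^-(t)$ count the cells containing $t$ and an earlier index, and define $d^+(t)$ similarly with later indices. Revealing the $e_t$ forwards or backwards shows that
$$\mathbb P_I(\mathcal E_\sigma)\le n^{-\sum_t\min(2,\,d^\pm(t))}$$
for either choice of sign.

Since $d^-(t)+d^+(t)\ge3$, the sum $\min(2,d^-(t))+\min(2,d^+(t))$ is at least $2$. It is at least $3$ if $t$ has both an earlier and a later neighbour in $J_\sigma$. If $y$ indices have this property, then
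$$\mathbb P_I(\mathcal E_\sigma)\le n^{-i-\lceil y/2\rceil}.$$

First order the indices by a depth-first search of $J_\sigma$, and suppose that $h$ of them have children. The other $i-h$ are pairwise non-adjacent. So they lie in at least $3(i-h)$ distinct cells, each containing an index with children. Hence $3(i-h)\le4h$, and this ordering has $y\ge h-1\ge3i/7-1$.

Next we show that $J_\sigma$ contains a path on five vertices, so that some ordering has $y\ge3$. A vertex of degree one shares three cells of size two with its neighbour. So no vertex has two neighbours of degree one. In particular $J_\sigma$ is not a star, and so it contains a path $t_1t_2t_3t_4$.

Suppose that there is no longer path. Some fifth vertex $t_5$ is adjacent to this path, without loss of generality at $t_3$. A neighbour of $t_4$ or $t_5$ other than $t_3$ would create a path on five vertices. So both have degree one, a contradiction.

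Thus (13) gives
$$2^i|\kappa_i|\le4^i\,i!^4\,n^{-\max(2,\;3i/14-1/2)}.$$
For $i\le\log^2n$ we have $4^ii!^4\le n^{i/100}$. Summing separately over $i<20$ and $i\ge20$ completes the proof. ∎

**Lemma 6.2.** *We have*
$$\kappa_3=\frac{48}{n}+O(n^{-2}),\qquad\kappa_4=-\frac{408}{n}+\frac{48|G[3]|}{n^2}+O(n^{-2}).$$

*Proof.* In a relevant pattern on $[3]$, any two indices share at least two cells. Hence $\mathbb P_\emptyset(\mathcal E_\sigma)=n^{-4}$. If $I\ne\emptyset$, revealing an index of $I$ last gives $\mathbb P_I(\mathcal E_\sigma)\le n^{-5}$.

Group the relevant patterns according to whether four, three, two or one of their cells equal $[3]$. Then
$$\sum_\sigma\omega(\sigma)=16+4\cdot8\cdot(1-3)+6\cdot4\cdot6-4\cdot2\cdot6=48 ,$$
which gives $\kappa_3$.

Now let $i=4$. We first show that $\mathbb P_I(\mathcal E_\sigma)\le n^{-6}$ when $I\ne\emptyset$. Say $4\in I$, and reveal $e_4$ last. This costs a factor $n^{-d}$, where $d\ge3$ is the number of cells containing $4$.

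At least three of the $\sigma_l$ have a cell containing a pair from $\{1,2,3\}$. Otherwise these indices would have at most $3+3+1+1<9$ incidences with cells. Suppose that we can choose pairs from three such partitions, not all equal. Then one pair avoids an index belonging to the other two. Revealing that pair first shows that $e_1,e_2,e_3$ cost a factor $n^{-3}$, as required.

If we cannot, then only one pair from $\{1,2,3\}$ shares any cell, say $\{1,2\}$. This pair costs $n^{-2}$. Index $3$ lies in three cells equal to $\{3,4\}$, so connectivity forces $d=4$, and again we obtain $n^{-6}$.

It follows that
$$\kappa_4=n^{-4}\sum_{(e_1,\dots,e_4)\in E^4}\ \sum_{\substack{\sigma\text{ relevant}\\(e_1,\dots,e_4)\in\mathcal E_\sigma}}\omega(\sigma)+O(n^{-2}).$$
Constant tuples contribute $O(n^{-2})$. Two other kinds of tuple remain.

*Two edges, each occurring twice.* The edges must intersect, so there are $3\cdot4n^2(n-1)$ such tuples. Suppose that $e_1=e_2$ and $e_3=e_4$ meet in $V_1$. Then $\sigma_2,\sigma_3,\sigma_4$ refine $\{\{1,2\},\{3,4\}\}$.

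Sum over these three partitions. Each of the two pairs contributes a factor $3-1=2$ if both its indices lie in cells of $\sigma_1$, and a factor $-1$ otherwise. The partition $\sigma_1$ must connect the pairs. So its cells are one set of size four, one of size three, two crossing pairs, or one crossing pair. The inner sum is therefore
$$(-6)\cdot4+4\cdot2\cdot(-2)+2\cdot1\cdot4+4\cdot(-1)\cdot1=-36 .$$

*Some edge occurs exactly once.* This edge meets the other three in three different parts, so all four edges are distinct. They correspond to four queens, each attacking the other three along three different lines. The pattern is then unique. It has six cells of size two, so $\omega(\sigma)=1$.

The directions of attack properly colour the edges of $K_4$ with at most four colours. So two of its three perfect matchings are monochromatic. The queens therefore form a parallelogram $z,z+u,z+v,z+u+v$ in $G^2$, with sides in two of the four directions. The diagonals $u+v$ and $u-v$ cannot have the same direction, as $n$ is odd, so they use the other two.

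Fix the two side directions and the direction of $u+v$. Each non-zero $u$ determines $v$, and each parallelogram arises from two pairs $(z,u)$. If the sides are horizontal and vertical, or are both diagonal, then $u-v$ always has the remaining direction. For the other four pairs of side directions, this happens exactly when $3u=0$. For example, $u=(h,0)$ and $v=(-h,-h)$ give $u-v=(2h,h)$.

So there are $n^2\big(n-1+2(|G[3]|-1)\big)$ parallelograms, each giving $24$ tuples. Since $-36\cdot12+24=-408$, the formula for $\kappa_4$ follows. ∎

*Proof of Theorem 3.3.* Let $\ell=\lfloor\log^2n\rfloor$. For $\ell<i<k_0$, Lemma 3.7 bounds the modulus of (12) by
$$\big(Ci^{-1/2}+C\sqrt{i/n}\big)^i\le2^{-i}.$$
These terms contribute $O(n^{-2})$ to $N_{k_0}(0)$.

Consider the entire function
$$\phi(t)=\exp\Big(\sum_{i\le\ell}\kappa_it^i/i!\Big)=\sum_{i\ge0}\phi_it^i .$$
We have $\phi_i=\mathbb EX^i/i!$ for $i\le\ell$. Lemmas 6.1 and 6.2 give $\phi(t)=\exp(-3t^2/2)+O(1/n)$ for $|t|\le2$. By Cauchy's estimates, $\phi_i=O(2^{-i})$ and $\phi''(1)=6\mathrm e^{-3/2}+O(1/n)$.

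For $i\le\ell$ we have $(n^i/(n)_i)^3=1+3i(i-1)/(2n)+O(i^4/n^2)$. Summing (12) therefore gives
$$N_{k_0}(0)=\phi(1)+\frac{3}{2n}\phi''(1)+O(n^{-2})=\mathrm e^{-3/2}\Big(1+\frac2n+\frac{\kappa_3}{6}+\frac{\kappa_4}{24}+\frac9n+O(n^{-2})\Big).$$
Lemma 6.2 finishes the proof, since $2+8-17+9=2$. ∎

### 6.2. Proof of the main result

*Proof of Theorem 1.2.* Since $\delta$ is small, Theorem 3.2 gives
$$|N_{k_1}(n-m)-N_{k_0}(n-m)|\le\sum_{k_0\le i<k_1}\Big(\frac{\mathrm em}{i}\Big)^i\Big(\frac{Ci}{m}\Big)^{3i/2}\le\sum_{i\ge k_0}\big(C\sqrt\delta\big)^i\le2^{1-k_0}.$$
Pascal's identity shows that
$$N_k(j+1)-N_k(j)=\binom{n-j-1}{k-1}\Delta^kr_j .$$
Sum this over $0\le j<n-m$ with $k=k_0$, and use Theorem 3.2 again. As $k_0=o(n)$,
$$|N_{k_0}(n-m)-N_{k_0}(0)|\le\binom n{k_0}\Big(\frac{Ck_0}{m}\Big)^{3k_0/2}\le O\big(\sqrt{k_0/n}\big)^{k_0}\le2^{-k_0}.$$
Theorem 3.1 now yields
$$r_n=n^2b(G)\big(N_{k_0}(0)+O(2^{-k_0})\big).$$
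The result follows from Theorem 3.3 and (1). ∎

## 7. Concluding remarks

The table compares Theorem 1.1 with the largest values of $T(n)$ listed in [13]. It is only an illustration, since we have not made the error constant explicit.

| $n$ | $T(n)\big/\big(\mathrm e^{-3/2}n^3n!^3/n^{2n}\big)$ | $1+2/n$ |
|---|---|---|
| 23 | 1.198 | 1.087 |
| 25 | 1.187 | 1.080 |
| 29 | 1.062 | 1.069 |
| 31 | 1.057 | 1.065 |

The proof relies throughout on the fact that two vertices in different parts determine exactly one edge. This fails for groups of even order, and it would be interesting to count their strong complete mappings. It also fails on the classical board. There Simkin [17] has determined the number of configurations up to a factor $\mathrm e^{o(n)}$, and our argument does not give an asymptotic formula.
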